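\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\a{{\alpha}}
\def\b{{\beta}}
\def\g{{\gamma}}
\def\t{{\theta}}
\def\l{{\lambda}}
\def\s{{\sigma}}
\def\k{{\kappa}}
\def\e{{\varepsilon}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\CH{{\mathcal H}}
\def\CJ{{\mathcal J}}
\def\CV{{\mathcal V}}
\def\CW{{\mathcal W}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimal cubature rules on the square]
{The number of nodes of minimal cubature rules on the square}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The least number of nodes of a positive cubature rule of degree $m$ is determined asymptotically for the weight functions
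$$
\CW_{\a,\b,\g}(x,y)=|x-y|^{2\a+1}|x+y|^{2\b+1}\big((1-x^2)(1-y^2)\big)^{\g}
$$
on $[-1,1]^2$, for all values of the parameters. It is $m^2/8+O(m)$ if $\g+\frac12$ is an integer and $m^2/6+o(m^2)$ otherwise, in particular for the constant weight. M\"oller's lower bound, known to be attained for $\g=\pm\frac12$, is shown to be attained in at most finitely many degrees for every other $\g$.
\end{abstract}

\maketitle

\section{Introduction}

A cubature rule is minimal if no rule of the same degree has fewer nodes. Let $W$ be a weight function on the square $\square=[-1,1]^2$ and let $\Pi_m^2$ be the space of real polynomials of total degree at most $m$. We say that a cubature rule has degree $m$ if
\begin{equation}\label{cuba}
 \int_\square f(x,y)W(x,y)\,dxdy=\sum_{k=1}^N\l_kf(x_k,y_k),\qquad f\in\Pi_m^2,
\end{equation}
whatever happens in degree $m+1$. The rule is positive if all $\l_k>0$. We denote by $N_m(W)$ the least $N$ for which there is a positive rule of degree $m$ with nodes in $\square$.

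Two lower bounds are classical. Every rule of degree $2n-2$ satisfies
\begin{equation}\label{gauss}
 N\ge\dim\Pi_{n-1}^2=\frac{n(n+1)}2
\end{equation}
(cf. \cite{St}). If $W(-x,-y)=W(x,y)$, then by a theorem of M\"oller \cite{M} every rule of degree $2n-1$ satisfies
\begin{equation}\label{moller}
 N\ge M_n:=\frac{n(n+1)}2+\left\lfloor\frac n2\right\rfloor .
\end{equation}
In terms of the degree $m$, both bounds are $m^2/8+O(m)$. The bound \eqref{moller} is attained for the product Chebyshev weights \cite{MP}. Xu \cite{X12} discovered that it is attained in degree $4n-1$ for a whole family $\CW_{\pm\frac12}$, built from an arbitrary weight of one variable, which contains the cases $\g=\pm\frac12$ of
\begin{equation}\label{Wabc}
 \CW_{\a,\b,\g}(x,y):=|x-y|^{2\a+1}|x+y|^{2\b+1}(1-x^2)^\g(1-y^2)^\g .
\end{equation}
For $\CW_{\a,\b,\pm\frac12}$ he settled the remaining odd degrees in \cite{X17}; see also the surveys \cite{X18,X24}.

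What happens for $\g\ne\pm\frac12$ was left open in \cite[Section 4]{X12}, even for $\a=\b=-\frac12$. This case includes the constant weight $\CW_{-\frac12,-\frac12,0}$, for which \eqref{moller} is known to be attained up to degree $11$ (see the table in \cite{RS}). In high degree the best bounds for the constant weight have been, to our knowledge, \eqref{gauss} and \eqref{moller} from below and the $m^2/4+O(m)$ nodes of the product Gaussian rule from above. Numerically computed rules \cite{FS,XG} have about $\frac13\dim\Pi_m^2\sim m^2/6$ nodes, which is the number suggested by counting unknowns.

Recently Huang \cite{H} proved that \eqref{gauss} is not asymptotically sharp on centrally symmetric convex bodies other than parallelograms and hexagons. His obstruction lies in the interior of the domain and is absent on the square. There he shows that positive rules need at least $(\frac16-o(1))m^2$ nodes for a suitable positive analytic multiple of the product Chebyshev weight. That class of weights does not contain the constant weight, nor any \eqref{Wabc} with $\g\ne-\frac12$.

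In the present paper we treat every $\g$. We shall show that, whenever \eqref{Wabc} is integrable, as $n\to\infty$,
\begin{equation}\label{main}
 N_{2n-1}(\CW_{\a,\b,\g})-M_n\quad
 \begin{cases}
 =0, & \g=\pm\frac12,\\
 \asymp n, & \g=\frac32,\frac52,\frac72,\ldots,\\
 \sim n^2/6, & \text{for all other }\g .
 \end{cases}
\end{equation}
The first line is Xu's theorem. The other two are proved here, in Theorems \ref{thm:half} and \ref{thm:limit}. In particular, for the constant weight,
$$
 \lim_{m\to\infty}\frac{N_m(1)}{m^2}=\frac16 .
$$
The lower bound behind the third line is explicit, holds for the full family $\CW_\g$, and does not need the rule to be positive. For the constant weight and degree $2n-1$ it reads $N\ge\lfloor 2n(n-1)/3\rfloor$, which exceeds \eqref{moller} from degree $21$ on. The matching upper bound holds for a large class of weights, and it shows that the constant in Huang's example is also sharp.

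The paper is organized as follows. Section 2 collects the background. Lower bounds are proved in Section 3 for a domain bounded by two lines and a parabola, and in Section 4 for the square. Asymptotically minimal rules are obtained in Section 5. The case of half-integer $\g$ is treated in Section 6.

\section{Preliminary and Background}

Throughout, $c$ and $C$ are positive constants that do not depend on the degree and may change from one occurrence to the next.

\subsection{Cubature rules and reproducing kernels}
Let $\CV_n$ be the space of orthogonal polynomials of degree $n$ and let $K_n(\cdot,\cdot)$ be the reproducing kernel of $\Pi_n^2$, both in $L^2(W)$. Consider a positive rule of degree $2n-2$ with nodes $z_1,\ldots,z_N$. The map
\begin{equation}\label{embed}
 f\mapsto\big(\sqrt{\l_k}\,f(z_k)\big)_{k=1}^N
\end{equation}
is an isometry of $\Pi_{n-1}^2$ into $\RR^N$. The orthogonal projection $Q$ onto the complement of its range satisfies
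\begin{equation}\label{Q}
 Q_{kl}=\delta_{kl}-\sqrt{\l_k\l_l}\,K_{n-1}(z_k,z_l),\qquad \rank Q=N-\dim\Pi_{n-1}^2 .
\end{equation}
If the rule has degree $2n-1$, then \eqref{embed} maps $\CV_n$ into the range of $Q$.

\subsection{Weight functions}
We use the weights of \cite{K74,SX,X12}, without normalization. Let $w$ be a weight function on $[-1,1]$ and let $\g>-1$. Put $\s:=2\g+1$, and assume that $w(s)w(t)|s-t|^\s$ is integrable on $[-1,1]^2$. The map $u=s+t$, $v=st$ takes $[-1,1]^2$ onto a domain $\Omega$ bounded by two lines and the parabola $u^2=4v$. On $\Omega$ let $W_\g(u,v):=w(s)w(t)(u^2-4v)^\g$. Then
\begin{equation}\label{intOmega}
 \int_\Omega fW_\g\,dudv=\frac12\int_{-1}^1\!\int_{-1}^1f(s+t,st)|s-t|^\s w(s)w(t)\,dsdt .
\end{equation}
A symmetric polynomial of degree at most $m$ in each of $s$ and $t$ is a polynomial of total degree at most $m$ in $(u,v)$.

The square is mapped four-to-one onto $\Omega$ by $u=2xy$, $v=x^2+y^2-1$, that is, by
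\begin{equation}\label{st}
 s,t=xy\pm\sqrt{(1-x^2)(1-y^2)} .
\end{equation}
The weight
$$
 \CW_\g(x,y):=w(s)w(t)\,|x^2-y^2|\,(1-x^2)^\g(1-y^2)^\g
$$
satisfies
\begin{equation}\label{intSquare}
 \int_\square f(2xy,x^2+y^2-1)\CW_\g(x,y)\,dxdy=4^{-\g}\int_\Omega fW_\g\,dudv .
\end{equation}
Moreover,
\begin{equation}\label{xpmy}
 (x\pm y)^2=(1\pm s)(1\pm t).
\end{equation}
Thus $w(t)=(1-t)^\a(1+t)^\b$ gives $\CW_\g=\CW_{\a,\b,\g}$. This weight is integrable when $\a,\b,\g>-1$ and $\a+\g,\,\b+\g>-\frac32$, which we always assume.

\subsection{Polynomial inequalities}
Under $x=\cos\t$, $y=\cos\phi$, a polynomial $P\in\Pi_m^2$ becomes a trigonometric polynomial in $z=(\t,\phi)\in\RR^2$ with frequencies in $mD$, where
$$
 D:=\{\xi\in\RR^2:|\xi_1|+|\xi_2|\le1\}.
$$
We denote it again by $P$. Let
$$
 \wt W(\t,\phi):=W(\cos\t,\cos\phi)|\sin\t\sin\phi|,\qquad d\mu:=\wt W\,dz,\qquad \Sigma:=[0,\pi]^2,
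$$
and $\|P\|_1:=\int_\Sigma|P|\,d\mu$. We call $W$ \emph{admissible} if
\begin{enumerate}
\item $\mu$ is doubling: $\mu(B(z,2r))\le C\mu(B(z,r))$ for all discs $B(z,r)\subset\RR^2$;
\item $\wt W$ is positive and $C^\infty$ on an open set $U\subset(0,\pi)^2$ of full measure.
\end{enumerate}

The weights $\CW_{\a,\b,\g}$ are admissible. Indeed, near any point, taken as the origin, $\wt W$ is comparable to a locally integrable product $\prod|\ell_i|^{e_i}$ with pairwise independent linear forms $\ell_i$. The integral of such a product over $B(z,r)$ is comparable to $r^2\prod(|\ell_i(z)|+r)^{e_i}$. To see this, take $r=1$ by homogeneity. For bounded $z$ both quantities are positive and continuous, and for large $z$ at most one of the lines $\ell_i=0$ comes near the disc. This gives (1) for small $r$, and periodicity gives it for the other $r$.

The next lemma is of a standard type (cf. \cite{Dai,MT}); we include its short proof. For $P\in\Pi_m^2$ let
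$$
 P^*(z):=\sup_{z'\in\RR^2}|P(z')|(1+m|z-z'|)^{-A},
$$
where $A$ is fixed so that $2^A$ exceeds the doubling constant.

\begin{lem}\label{lem:max}
If $W$ is admissible, $m\ge1$ and $P\in\Pi_m^2$, then
\begin{equation}\label{bern}
 |\partial^jP(z')|\le Cm^{|j|}(1+m|z-z'|)^AP^*(z),\qquad |j|\le2,
\end{equation}
\begin{equation}\label{max}
 \|P^*\|_1\le C\|P\|_1\qquad\text{and}\qquad\|P\|_\infty\le Cm^A\|P\|_1 .
\end{equation}
\end{lem}

\begin{proof}
We have $P=P*m^2\varphi(m\,\cdot)$ for a Schwartz function $\varphi$ with $\widehat\varphi=1$ on $D$. Differentiating gives \eqref{bern}. Hence, for $0<\delta<1$ and $B=B(z',\delta/m)$,
$$
 |P(z')|\le\frac1{\mu(B)}\int_B|P|\,d\mu+C\delta(1+m|z-z'|)^AP^*(z).
$$
Divide by $(1+m|z-z'|)^A$, take the supremum over $z'$, and fix $\delta$ so small that the last term is absorbed. By the doubling property,
$$
 P^*(z)\le C\int_{\RR^2}\frac{|P(z')|\,d\mu(z')}{(1+m|z-z'|)^A\,\mu(B(z',1/m))} .
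$$
The choice of $A$ gives $\int_{\RR^2}(1+m|z-z'|)^{-A}d\mu(z)\le C\mu(B(z',1/m))$. Integrating over a period in $z$ therefore proves the first inequality of \eqref{max}. The second follows from $\|P\|_\infty\le Cm^AP^*(z)$, $z\in\Sigma$.
\end{proof}

\section{Lower bounds on the domain $\Omega$}

For $W_{\pm\frac12}$ there are Gaussian rules, that is, rules of degree $2n-1$ with $\dim\Pi_{n-1}^2$ nodes \cite{SX}. In this section and the next we assume instead that $\g+\frac12\notin\ZZ$, and we put
$$
 \k:=\lfloor\g+\tfrac32\rfloor,\qquad\text{so that}\qquad 2\k-2<\s<2\k .
$$
For $f\in\RR[s,t]$ write $\wt f(s,t):=f(t,s)$ and
$$
 B_w(f):=\int_{-1}^1\!\int_{-1}^1f(s,t)\wt f(s,t)\,|s-t|^\s w(s)w(t)\,dsdt .
$$
The bound \eqref{gauss} comes from the positivity of $\int f^2W$. We replace $f^2$ by $f\wt f$. If $f$ has small degree in $s$ and large degree in $t$, then $f\wt f$ has a lower degree in each variable than $f^2$ has in $t$. The form $B_w$ is indefinite, but it turns out to be definite on a large subspace.

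\begin{prop}\label{prop:definite}
Let $a,b\ge0$ be integers. Among the polynomials of degree less than $a$ in $s$ and less than $b$ in $t$ there is a subspace $F$ with
$$
 \dim F\ge ab-\frac{a(a-1)}2-\k a
$$
such that $(-1)^\k B_w(f)>0$ for all nonzero $f\in F$.
\end{prop}

\begin{proof}
Expand $f(s,t)=\sum_{i=0}^{a-1}(s-t)^ig_i(t)$, and define $F$ by the linear conditions
\begin{equation}\label{moments}
 \int_{-1}^1t^rg_i(t)w(t)\,dt=0,\qquad 0\le r<i+\k,\quad 0\le i<a .
\end{equation}
There are $a(a-1)/2+\k a$ of them. Extend $w$ by zero, and let $G_i$ be the $i$-fold integral of $g_iw$ from $-\infty$. By \eqref{moments}, $G_i$ is supported in $[-1,1]$ and its moments of order less than $\k$ vanish. Also $G_0=g_0w$, and $G_i$ is bounded for $i\ge1$.

With $k_r(x):=x^r|x|^\s$ we have
$$
 B_w(f)=\sum_{i,j}(-1)^j\iint k_{i+j}(s-t)\,G_i^{(i)}(t)\,G_j^{(j)}(s)\,dsdt .
$$
For $r\ge1$ the function $k_r$ is locally absolutely continuous and $k_r'=(r+\s)k_{r-1}$. We integrate by parts $i$ times in $t$ and $j$ times in $s$. The latter steps produce a second factor $(-1)^j$, so that
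$$
 B_w(f)=\sum_{i,j}\frac{\Gamma(\s+1+i+j)}{\Gamma(\s+1)}\iint|s-t|^\s G_i(t)G_j(s)\,dsdt .
$$
All these integrals converge absolutely. Euler's integral for the gamma function now gives
\begin{equation}\label{BwE}
 B_w(f)=\frac1{\Gamma(\s+1)}\int_0^\infty\rho^\s e^{-\rho}\,E\Big(\sum_i\rho^iG_i\Big)\,d\rho,
\end{equation}
where $E(G):=\iint|s-t|^\s G(s)G(t)\,dsdt$.

It is classical (cf. \cite{Mi}) that $(-1)^\k E(G)>0$ if $G\ne0$ and the moments of $G$ of order less than $\k$ vanish. In fact, for $x\ne0$,
$$
 \Gamma(-\tfrac\s2)|x|^\s=\int_0^\infty\Big(e^{-rx^2}-\sum_{l<\k}\frac{(-rx^2)^l}{l!}\Big)r^{-1-\s/2}\,dr,
$$
and the integrand has constant sign, which justifies Fubini's theorem. The polynomial terms contribute nothing to $E(G)$, the Gaussian kernel is strictly positive definite, and $\Gamma(-\frac\s2)$ has the sign $(-1)^\k$.

If $f\ne0$, then some $G_i\ne0$, so $\sum\rho^iG_i\ne0$ for all but finitely many $\rho$. The assertion follows from \eqref{BwE}.
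\end{proof}

To optimize over $a$ we use the identity
\begin{equation}\label{floor}
 \frac{a(2h+1-3a)}2=\left\lfloor\frac{h(h+1)}6\right\rfloor
 \qquad\text{for}\quad a=\left\lfloor\frac{h+1}3\right\rfloor,\quad h=0,1,2,\ldots.
\end{equation}
It holds because the left side is an integer, six times it equals $h(h+1)-(3a-h)(3a-h-1)$, and the last product is $0$ or $2$.

\begin{thm}\label{thm:Omega}
Let $\g+\frac12\notin\ZZ$ and $m\ge\k$. Every cubature rule of degree $m$ for $W_\g$, with real weights and with nodes in $\Omega$, satisfies
$$
 N\ge\left\lfloor\frac{(m+2-\k)(m+3-\k)}6\right\rfloor .
$$
If $\k$ is odd, the same holds for positive rules with nodes anywhere in $\RR^2$.
\end{thm}

\begin{proof}
Let $h=m+2-\k$, take $a$ as in \eqref{floor}, and let $b=m+2-a$. The space $F$ of Proposition \ref{prop:definite} has dimension at least $\lfloor h(h+1)/6\rfloor$. For $f\in F$, the product $f\wt f$ is symmetric and of degree at most $m$ in each variable, so it is a polynomial of degree at most $m$ in $(u,v)$.

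Suppose that $N<\dim F$. For each node with $u^2\ge4v$ choose one real pair $(s,t)$ that is mapped to it, and choose a nonzero $f\in F$ that vanishes at these pairs. Then $f\wt f$ vanishes at these nodes. At any other node $t=\bar s$, so that $f\wt f=|f(s,\bar s)|^2\ge0$. The cubature sum of $f\wt f$ is therefore zero in the first case of the theorem and nonnegative in the second. But by \eqref{intOmega} the integral is $\frac12B_w(f)$, which is nonzero and has the sign $(-1)^\k$.
\end{proof}

For $|\g|<\frac12$ the bound is exactly $\lfloor\frac13\dim\Pi_m^2\rfloor$, for every $w$.

\section{Lower bounds on the square}

In \cite{X12} the Gaussian rules on $\Omega$ are carried over to the square by symmetry. A lower bound cannot be carried over so directly, since a rule on the square need not be symmetric. We therefore use all four symmetry classes of polynomials at once.

\begin{thm}\label{thm:lower}
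Let $w$ be arbitrary, $\g+\frac12\notin\ZZ$ and $m\ge2\k$. Every cubature rule of degree $m$ for $\CW_\g$, with real weights and with nodes in $\square$, satisfies
\begin{equation}\label{lower}
 N\ge\left\lfloor\frac{(m-2\k)(m-2\k+1)}6\right\rfloor+\left\lfloor\frac m2\right\rfloor+1-\k .
\end{equation}
If $\k$ is odd, the same holds for positive rules with nodes anywhere in $\RR^2$.
\end{thm}

\begin{proof}
Let
$$
 e_0=1,\qquad e_1=x+y,\qquad e_2=x-y,\qquad e_3=x^2-y^2,
$$
and $d_i=\deg e_i$. Let $w_0,\ldots,w_3$ be $w$ multiplied by $1$, $1+t$, $1-t$, $1-t^2$, respectively. Write $m=p+q$ with integers $p,q\ge0$, and put
$$
 a_i=\left\lfloor\frac{p-d_i}2\right\rfloor+1,\qquad b_i=\left\lfloor\frac{q-d_i}2\right\rfloor+1 .
$$
Let $F_i$ be the space given by Proposition \ref{prop:definite} for $w_i,a_i,b_i$. For $(f_0,\ldots,f_3)\in F_0\times\cdots\times F_3$, and with $s,t$ as in \eqref{st}, define
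$$
 \Psi(x,y):=\Big(\sum_ie_if_i(s,t)\Big)\Big(\sum_je_jf_j(t,s)\Big)
 =\frac12\sum_{i,j}e_ie_j\big(f_i\wt f_j+\wt f_if_j\big).
$$
The polynomial $f_i\wt f_j+\wt f_if_j$ is symmetric and of degree at most $(m-d_i-d_j)/2$ in each of $s,t$. Hence it is a polynomial in $2xy$ and $x^2+y^2-1$ whose degree in $(x,y)$ is at most $m-d_i-d_j$. It follows that $\Psi\in\Pi_m^2$.

The reflections in the two diagonals preserve $\CW_\g$, $2xy$ and $x^2+y^2-1$. If $i\ne j$, one of them changes the sign of $e_ie_j$, so these terms integrate to zero. By \eqref{intOmega}, \eqref{intSquare} and \eqref{xpmy},
$$
 \int_\square\Psi\,\CW_\g\,dxdy=\frac{4^{-\g}}2\sum_{i=0}^3B_{w_i}(f_i).
$$
This is nonzero and has the sign $(-1)^\k$, unless all $f_i$ are zero.

At a node in $\square$ the numbers $s,t$ are real, and the vanishing of the first factor of $\Psi$ is one linear condition on $(f_0,\ldots,f_3)$. At a node outside $\square$, either the same is true, or $t=\bar s$ and $\Psi\ge0$ automatically. As in the proof of Theorem \ref{thm:Omega}, we conclude that $N\ge\sum\dim F_i$.

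Distinguishing the parities of $p$ and $q$, we find
$$
 \sum a_i=2p+1,\qquad\sum\frac{a_i(a_i-1)}2=\frac{p(p-1)}2,\qquad\sum a_ib_i=pq+\left\lfloor\frac m2\right\rfloor+1 .
$$
Consequently, with $h=m-2\k$,
$$
 N\ge\frac{p(2h+1-3p)}2+\left\lfloor\frac m2\right\rfloor+1-\k .
$$
The choice $p=\lfloor(h+1)/3\rfloor$ and \eqref{floor} give \eqref{lower}.
\end{proof}

The constant weight corresponds to $\k=1$.

\begin{cor}
Let $W=1$, or more generally $W=\CW_\g$ with $|\g|<\frac12$. Consider a rule of degree $m\ge2$ that is positive or has its nodes in $\square$. Then
$$
 N\ge\left\lfloor\frac{(m-1)(m-2)}6\right\rfloor+\left\lfloor\frac m2\right\rfloor,
$$
which equals $\lfloor2n(n-1)/3\rfloor$ for $m=2n-1$. In particular, such a rule attains neither \eqref{gauss} nor \eqref{moller} if $m\ge20$.
\end{cor}

For example, in degree $55$ the bound is $504$, whereas \eqref{moller} gives $420$.

\section{Asymptotically minimal cubature rules}

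Our goal in this section is to show that the constant $\frac16$ in \eqref{lower} is the right one. We start from a rule that is nearly exact and correct it by moving its nodes and weights. The correction is possible if a polynomial is controlled by its values and gradients at the nodes. Sampling inequalities have been used to pass to exact rules before, for example in \cite{BRV}, and lattices are patched together in \cite{H} to obtain approximate rules. What is needed here is a lattice for which the three data per node are used with almost no waste.

\subsection{A lattice for values and gradients}
Fix $\e>0$. Let $\Gamma$ be the lattice of all $\xi\in\RR^2$ with
$$
 (\xi_1+\xi_2,\ \xi_1-\xi_2)=(1+\e)\big(j,\tfrac23k\big),\qquad j,k\in\ZZ,\quad j\equiv k\pmod2 .
$$
Its covolume is $\frac23(1+\e)^2$. The dual lattice $\Lambda=\{p:p\cdot\xi\in2\pi\ZZ\text{ for all }\xi\in\Gamma\}$ has covolume $a=6\pi^2/(1+\e)^2$. Hence $\Lambda_m:=m^{-1}\Lambda$ has $(1+\e)^2m^2/6+O(m)$ points in $\Sigma$.

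Since $D=\{|\xi_1+\xi_2|\le1,\ |\xi_1-\xi_2|\le1\}$, we have
\begin{equation}\label{GammaD}
 \Gamma\cap D=\{0\}.
\end{equation}
Moreover, on the intersection of $\Gamma$ with a translate of $D$, the index $j$ takes at most two consecutive values and $k$ at most three. The intersection thus lies in a set with indices $(j,k)$, $(j\pm1,k+1)$, $(j,k+2)$, for one choice of the sign. In particular, it is affinely independent. This leads to a sampling formula with derivatives in the manner of Papoulis \cite{P}.

\begin{lem}\label{lem:sampling}
For every $r>2$ there is $C=C(r,\e)$ such that, for $P\in\Pi_m^2$ and $z\in\RR^2$,
$$
 |P(z)|\le C\sum_{p\in\Lambda_m}\frac{|P(p)|+m^{-1}|\nabla P(p)|}{(1+m|z-p|)^r}.
$$
\end{lem}

\begin{proof}
We claim that there are $\psi_0\in C_c^\infty(\RR^2)$ and $\psi\in C_c^\infty(\RR^2;\RR^2)$ with
\begin{equation}\label{psi}
 \psi_0(\zeta)+\xi\cdot\psi(\zeta)=\delta_{\xi,\zeta}\qquad\text{whenever }\xi\in D,\ \zeta-\xi\in\Gamma .
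\end{equation}
Given $\zeta_0$, let $G=\Gamma\cap(\zeta_0-D)$. By affine independence there is an affine function $\ell$ with $\ell(g)=\delta_{g,0}$ on $G$; if $\zeta_0\notin D$ we take $\ell=0$. For $\zeta$ near $\zeta_0$ we have $\Gamma\cap(\zeta-D)\subset G$. So the coefficients of the affine function $\xi\mapsto\ell(\zeta-\xi)$ solve \eqref{psi} near $\zeta_0$. A partition of unity proves the claim.

Let $\check\psi_0$ and $\check\psi$ be the inverse Fourier transforms. For $\xi\in D$, Poisson's formula and \eqref{psi} give
$$
 a\sum_{p\in\Lambda}e^{i\xi\cdot p}\big[\check\psi_0(z-p)+\xi\cdot\check\psi(z-p)\big]
 =\sum_{\zeta\in\xi+\Gamma}\big[\psi_0(\zeta)+\xi\cdot\psi(\zeta)\big]e^{i\zeta\cdot z}=e^{i\xi\cdot z}.
$$
Hence $f(z)=P(z/m)$ equals $a\sum_{p\in\Lambda}[f(p)\check\psi_0(z-p)-i\nabla f(p)\cdot\check\psi(z-p)]$. Since $\check\psi_0$ and $\check\psi$ are Schwartz functions, the lemma follows.
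\end{proof}

\subsection{Construction of the cubature rules}

\begin{thm}\label{thm:upper}
If $W$ is admissible, then $\limsup_{m\to\infty}N_m(W)/m^2\le\frac16$.
\end{thm}

\begin{proof}
Fix $\e>0$, and let $K$ be a large integer to be chosen. Take a finite union of closed squares $U'\subset U$ with $|\Sigma\setminus U'|<\e/K^2$. Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on $U'$, and put $g=\chi\wt W\in C_c^\infty(U)$. In this proof the constants $C$ may depend on $W$ and $\e$, but \emph{not} on $K$ or $\chi$. The degree $m$ is large in terms of $K$ and $\chi$, and $o(1)$ refers to $m\to\infty$, uniformly in $P\in\Pi_m^2$.

The initial rule has two kinds of nodes.
\begin{enumerate}
\item The points $p\in\Lambda_m$ with $g(p)>0$, with the weights $\l_p=am^{-2}g(p)$.
\item Divide $\Sigma$ into squares $S$ of side $\pi/(Km)$. If $\l_S:=\int_S(1-\chi)\,d\mu>0$, we take the center $z_S$ of $S$ with the weight $\l_S$.
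\end{enumerate}
We list all these nodes and weights as $z_k$, $\l_k$. A square of the second kind is not contained in $U'$, so the total number of nodes is at most
\begin{equation}\label{count}
 \Big(\frac{(1+\e)^2}6+\e+o(1)\Big)m^2 .
\end{equation}
We claim that, for all $P\in\Pi_m^2$,
\begin{align}
 &\sum_k\l_kP^*(z_k)\le C\|P\|_1,\label{MZup}\\
 &\Big|\sum_k\l_kP(z_k)-\int_\Sigma P\,d\mu\Big|\le\Big(\frac CK+o(1)\Big)\|P\|_1,\label{approx}\\
 &\|P\|_1\le C\sum_k\l_k\big(|P(z_k)|+m^{-1}|\nabla P(z_k)|\big),\label{MZlow}
\end{align}
where \eqref{MZlow} requires $K\ge K_0(W,\e)$.

Near the support of $g$, the function $\wt W$ is uniformly continuous and bounded below. Hence $\l_p$ is at most twice the $\mu$-measure of the cell of $\Lambda_m$ at $p$. Also $\l_S\le\mu(S)$. On each cell and on each $S$, the function $P^*$ varies by at most a constant factor. So \eqref{MZup} follows from \eqref{max}.

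By \eqref{bern} and \eqref{max},
\begin{equation}\label{osc}
 \sum_S\int_S|P-P(z_S)|\,d\mu\le\frac CK\|P\|_1 .
\end{equation}
By \eqref{GammaD}, the distance from $mD$ to $m\Gamma\setminus\{0\}$ is at least $cm$. As $\widehat g$ decreases rapidly, Poisson's formula shows that $\sum_p\l_pP(p)-\int gP\,dz$ is $O(m^{-r})\|P\|_\infty$ for every $r$. By \eqref{max} it is $o(1)\|P\|_1$. Together with \eqref{osc} this proves \eqref{approx}.

For \eqref{MZlow}, write $E_p=|P(p)|+m^{-1}|\nabla P(p)|$. We use Lemma \ref{lem:sampling} with $r=A+4$, the inequality $g(z)\le g(p)+\|\nabla g\|_\infty|z-p|$, and \eqref{bern}. They give
$$
 g(z)|P(z)|\le C\sum_{p\in\Lambda_m}\frac{g(p)E_p}{(1+m|z-p|)^{A+4}}+\frac{C\|\nabla g\|_\infty}m\,P^*(z).
$$
Integrating over the support of $g$, where $\wt W$ is bounded below, we obtain
$$
 \int_\Sigma\chi|P|\,d\mu\le C\sum_p\l_pE_p+o(1)\|P\|_1 .
$$
By \eqref{osc}, $\int_\Sigma(1-\chi)|P|\,d\mu\le\sum_S\l_S|P(z_S)|+CK^{-1}\|P\|_1$. Adding the two estimates and absorbing the small multiples of $\|P\|_1$ proves \eqref{MZlow}.

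It remains to correct the rule, which we do by the iteration of Graves \cite{G}. For $\tau=(\tau_k,\tau_k')_k$ with $\tau_k\in\RR$ and $\tau_k'\in\RR^2$, let $|\tau|=\max_k\max\{|\tau_k|,|\tau_k'|\}$. Define linear functionals on $(\Pi_m^2,\|\cdot\|_1)$ by
$$
 \Phi(\tau)P=\sum_k\l_k(1+\tau_k)P\big(z_k+m^{-1}\tau_k'\big),\qquad \mathcal IP=\int_\Sigma P\,d\mu .
$$
By \eqref{MZlow} and the Hahn--Banach theorem, every functional $\ell$ equals $\Phi'(0)\tau$ for some $\tau$ with $|\tau|\le C_1\|\ell\|$. By \eqref{bern} and \eqref{MZup}, $\|\Phi'(\tau)-\Phi'(0)\|\le C_2|\tau|$ for $|\tau|\le1$. The constants $C_1$ and $C_2$ do not depend on $K$. Let $r=\min\{\frac12,(2C_1C_2)^{-1}\}$. By \eqref{approx} we can fix $K\ge K_0$ so that $\|\mathcal I-\Phi(0)\|\le r/(2C_1)$ for large $m$.

Put $\tau^{(0)}=0$ and $\tau^{(i+1)}=\tau^{(i)}+\delta^{(i)}$, where
$$
 \Phi'(0)\delta^{(i)}=\mathcal I-\Phi(\tau^{(i)}),\qquad|\delta^{(i)}|\le C_1\|\mathcal I-\Phi(\tau^{(i)})\| .
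$$
By induction, $|\tau^{(i+1)}|\le r$ and
$$
 \|\mathcal I-\Phi(\tau^{(i+1)})\|\le C_2r|\delta^{(i)}|\le\tfrac12\|\mathcal I-\Phi(\tau^{(i)})\| .
$$
The limit $\tau$ satisfies $\Phi(\tau)=\mathcal I$ and $|\tau|\le\frac12$. In the variables $(x,y)$, $\Phi(\tau)$ is a positive rule of degree $m$ with nodes in $\square$, whose number is bounded by \eqref{count}. Since $\e$ is arbitrary, the proof is complete.
\end{proof}

Theorems \ref{thm:lower} and \ref{thm:upper} together give the third line of \eqref{main}.

\begin{thm}\label{thm:limit}
Let $\g+\frac12\notin\ZZ$. If $W=\CW_{\a,\b,\g}$, or more generally if $W=\CW_\g$ is admissible, then
$$
 \lim_{m\to\infty}\frac{N_m(W)}{m^2}=\frac16 .
$$
\end{thm}

\section{Minimal cubature rules for half-integer $\g$}

When $\g+\frac12$ is an integer the argument of Section 3 breaks down, and $N_m$ is indeed $m^2/8+O(m)$. We show that M\"oller's bound is nevertheless missed for $\g\ge\frac32$. The reason is that the reproducing kernels at the nodes near an edge cannot be nearly orthogonal. Limits of kernels and the projection \eqref{Q} are used in a similar way in \cite{H}, at interior points.

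Throughout this section $W=\CW_{\a,\b,\g}$ with $\g>\frac12$.

\subsection{The reproducing kernel near an edge}
Let $I=[\frac\pi3,\frac{2\pi}3]$. For $\t\in I$ and $q=(s,t)\in\RR\times[0,\infty)$ put
$$
 z_n(\t;q):=\big(\cos(\t+\tfrac sn),\ \cos\tfrac tn\big)\in\square .
$$
Let $\CJ(t):=(t/2)^{-\g}J_\g(t)$, where $J_\g$ is the Bessel function. Then $\CJ$ is entire, $\CJ(0)\ne0$, and its positive zeros are simple. Define
$$
 \CH_b(q,q'):=\int_0^b\frac{\sin((b-\rho)(s-s'))}{s-s'}\,\CJ(\rho t)\CJ(\rho t')\,\rho^{2\g+1}d\rho,\qquad\CH:=\CH_1 .
$$
Note that $\CH(q,q)>0$.

\begin{lem}\label{lem:kernel}
There is a positive continuous function $h$ on $I$ such that, for $n'=n-1$ and for $n'=n$,
$$
 n^{-2\g-3}K_{n'}\big(z_n(\t;q),z_n(\t;q')\big)\to h(\t)\CH(q,q'),
$$
uniformly for $\t\in I$ and bounded $q,q'$.
\end{lem}

\begin{proof}
Consider first the admissible weight $W^0=(1-x^2)^{-1/2}(1-y)^\g$. Its orthogonal polynomials are $T_k(x)P_l^{(\g,0)}(y)$, and its kernel at the two points in question is
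$$
 K^0_{n'}=\frac1\pi\sum_{l=0}^{n'}\frac{2l+\g+1}{2^{\g+1}}P_l^{(\g,0)}(\cos\tfrac tn)P_l^{(\g,0)}(\cos\tfrac{t'}n)
 \Big(\sum_{k=0}^{n'-l}\cos\tfrac{k(s-s')}n+O(1)\Big).
$$
The Mehler--Heine formula \cite[Theorem 8.1.1]{Sz} states that $l^{-\g}P_l^{(\g,0)}(\cos\frac tl)\to\CJ(t)$ uniformly for bounded $t$. Passing to the limit in the Riemann sums, we obtain
\begin{equation}\label{model}
 n^{-2\g-3}K^0_{n'}\to2^{-\g}\pi^{-1}\CH_b(q,q')\qquad\text{if }n'/n\to b>0 .
\end{equation}

We pass to $W$ by Lubinsky's localization method \cite{L}. The ratio $W/W^0$ is positive and continuous near $z_*=(\cos\t,1)$; let $H$ be its value at $z_*$. For small $\e>0$ let $k=\lfloor\e n\rfloor$ and $g(z)=(1-|z-z_*|^2/9)^k$. On $\square$ we have $0<g\le1$, and $g$ is exponentially small outside any neighborhood of $z_*$. By \eqref{max}, uniformly for $f\in\Pi_n^2$,
$$
 H\|fg\|_{L^2(W^0)}^2\le(1+o(1))\|f\|_{L^2(W)}^2,\qquad\|fg\|_{L^2(W)}^2\le(1+o(1))H\|f\|^2_{L^2(W^0)} .
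$$
Let $z_1,z_2$ be the two points, and $c_1,c_2\in\RR$. Then $g_i:=g(z_i)\to1$. The quantity $\sum c_ic_jK_{n'}(z_i,z_j)$ is the squared norm of the functional $f\mapsto\sum c_if(z_i)$ on $\Pi_{n'}^2$. Hence
\begin{align*}
 (1-o(1))\sum c_ic_jg_ig_jK^0_{n'-2k}(z_i,z_j)&\le H\sum c_ic_jK_{n'}(z_i,z_j)\\
 &\le(1+o(1))\sum\frac{c_ic_j}{g_ig_j}K^0_{n'+2k}(z_i,z_j).
\end{align*}
Apply \eqref{model} with $b=1\pm2\e$, let $\e\to0$, and polarize.
\end{proof}

\begin{lem}\label{lem:nodes}
There is $R\ge1$ such that, for large $n$ and every $\t_*\in I$, each positive rule of degree $2n-2$ with nodes in $\square$ has a node $z_n(\t_*;(s,t))$ with $|s|\le R$ and $0\le t\le R$.
\end{lem}

\begin{proof}
Fix an integer $r>\g+4$. Let $k=\lfloor(n-2)/(2r)\rfloor$ and $d(\tau)=(2k+1)^{-1}\sum_{|j|\le k}e^{ij\tau}$. Define $g\in\Pi_{n-2}^2$ and $f\in\Pi_2^2$ by
$$
 g=[d(\t-\t_*)+d(\t+\t_*)]^rd(\phi)^r,\qquad f=n^2(x-\cos\t_*)^2+n^4(1-y)^2 .
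$$
On $\Sigma$ we have $|g|\le C(1+n|\t-\t_*|)^{-r}(1+n\phi)^{-r}$, and $g\ge\frac12$ if $|\t-\t_*|\le c/n$ and $\phi\le c/n$. Since $\wt W\asymp\phi^{2\g+1}$ near $I\times\{0\}$, it follows that
$$
 \int_\square g^2W\ge cn^{-2\g-3},\qquad\int_\square fg^2W\le Cn^{-2\g-3}.
$$
The rule evaluates both integrals exactly, so $f\le C/c$ at some node.
\end{proof}

The next lemma fails for $\g=\pm\frac12$. Its proof, which looks at points far apart, is modeled on the study of orthogonal exponentials on the disk (cf. \cite{F}).

\begin{lem}\label{lem:nonorth}
There are an integer $L$ and $\eta\in(0,\frac12)$ with the following property. Among any points $q_i=(s_i,t_i)$, $1\le i\le L$, with $|s_i-3Ri|\le R$ and $0\le t_i\le R$, there are two, with $i\ne k$, such that
$$
 |\CH(q_i,q_k)|\ge3\eta\sqrt{\CH(q_i,q_i)\CH(q_k,q_k)} .
$$
\end{lem}

\begin{proof}
Otherwise a diagonal argument yields an infinite sequence of such points with $\CH(q_i,q_k)=0$ for all $i\ne k$. Passing to a subsequence, we may assume that $t_i\to t_*$ and $s_{i+1}\ge4s_i>0$.

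Let $\varphi_{ik}(\rho)=\CJ(\rho t_i)\CJ(\rho t_k)\rho^{2\g+1}$. Since $2\g+1>2$, this function and its first two derivatives vanish at $0$, and the third derivatives lie in a compact subset of $L^1(0,1)$. Three integrations by parts and the Riemann--Lebesgue lemma give, with $S=s_i-s_k$,
$$
 0=S^2\CH(q_i,q_k)=\varphi_{ik}(1)-\varphi_{ik}''(1)S^{-2}+o(S^{-2})
$$
as $i,k\to\infty$, $i\ne k$. Hence $\CJ(t_*)=0$, and then
$$
 a_{ik}:=\CJ(t_i)\CJ(t_k)(s_i-s_k)^2\to2t_*^2\CJ'(t_*)^2>0 .
$$
Thus, for four consecutive large indices $i<j<k<l$, the ratio
$$
 \frac{a_{ij}a_{kl}}{a_{ik}a_{jl}}=\frac{(s_j-s_i)^2(s_l-s_k)^2}{(s_k-s_i)^2(s_l-s_j)^2}
$$
is close to $1$. But its right side is at most $(s_j/s_k)^2\le\frac1{16}$.
\end{proof}

\subsection{A stable form of M\"oller's bound}
We must show that the nodes lost at the edge come on top of the $\lfloor n/2\rfloor$ in \eqref{moller}. That term is half the rank of a skew-symmetric matrix (cf. \cite{X24}), and we need this rank to survive small perturbations.

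A sequence of matrices, indexed by $n$, is called \emph{negligible} if it is the sum of a sequence of rank $o(n)$ and a sequence of trace norm $o(n)$. For a square matrix $X$ let $\Delta X:=(X_{k+1,l}-X_{k,l+1})_{k,l}$. Then $\rank\Delta X\le2\rank X$, and $\Delta$ preserves negligibility.

For $1\le k\le n-1$ let $V_k$ be the orthogonal projection of $T_k(x)T_{n-k}(y)$ onto $\CV_n$, and let $G$ be the Gram matrix of the $V_k$ in $L^2(W)$. The norms $\|V_k\|$ are bounded, so $\tr G=O(n)$.

\begin{lem}\label{lem:gram}
If $Z$ is negligible, then $\rank(\Delta G+Z)=n-o(n)$.
\end{lem}

\begin{proof}
We use a prediction problem of the type studied in \cite{HL}. Let $\la f,g\ra=\frac14\int_{[-\pi,\pi]^2}f\bar g\,d\mu$, which extends the inner product of $L^2(W)$. Let $\mathcal S$ be the closed span of the functions $e^{i(j\t+k\phi)}$ with $j+k<0$, and let $\omega$ be the component of $1$ orthogonal to $\mathcal S$. Multiplication by $e^{\pm i(\t-\phi)}$ preserves $\mathcal S$, so
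$$
 t_j:=\la e^{ij(\t-\phi)},\omega\ra=\la e^{ij(\t-\phi)}\omega,\omega\ra=\int_{-\pi}^\pi e^{ijb}\Theta(b)\,db,
$$
where $\Theta(b)=\frac14\int_{-\pi}^\pi(|\omega|^2\wt W)(\phi+b,\phi)\,d\phi$.

The function $\omega$ is a limit of trigonometric polynomials $\omega'\in1+\mathcal S$ whose nonconstant terms have $j+k<0$. On each line $\t=\phi+b$, such an $\omega'$ is a polynomial in $e^{-i\phi}$ with constant term $1$, so the mean of $\log|\omega'|$ is nonnegative. By Jensen's inequality and a passage to the limit,
$$
 \Theta(b)\ge\frac\pi2\exp\Big(\frac1{2\pi}\int_{-\pi}^\pi\log\wt W(\phi+b,\phi)\,d\phi\Big)>0\qquad\text{a.e.}
$$

Let $\Phi_k$ be the average of $e^{i(k\t+(n-k)\phi)}\omega$ over the four sign changes of $(\t,\phi)$. Since $\omega\perp\mathcal S$, we have $\Phi_k\perp\Pi_{n-1}^2$ and
$$
 \la V_k,\Phi_l\ra=\la\cos k\t\cos(n-k)\phi,\ e^{i(l\t+(n-l)\phi)}\omega\ra=\tfrac14t_{k-l}.
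$$
Take $\omega'$ as above with $\|\omega-\omega'\|<\e$, and define $\Phi_k'$ in the same way from $\omega'$. If $k$ and $n-k$ exceed the degree of $\omega'$, then $\Phi_k'$ equals $T_k(x)T_{n-k}(y)$ plus a polynomial of degree less than $n$. Then $V_k-\Phi_k$ is the component of $\Phi_k'-\Phi_k$ orthogonal to $\Pi_{n-1}^2$, and its norm is less than $\e$. Consequently $\sum_k\|V_k-\Phi_k\|^2=o(n)$, and the matrix
$$
 G-\tfrac14(t_{k-l})_{k,l}=(\la V_k,V_l-\Phi_l\ra)_{k,l}
$$
has trace norm $o(n)$.

Up to a negligible matrix, $\Delta G+Z$ is therefore a fixed nonzero multiple of the Toeplitz matrix with entries $\int e^{i(k-l)b}\Theta(b)\sin b\,db$. By Szeg\H o's theorem, in the form proved in \cite{TZ}, the normalized eigenvalue counting measures of the Toeplitz matrices with a real symbol in $L^1$ converge weakly to the distribution of the symbol. Our symbol is nonzero a.e. So for each $\e>0$ there is $\delta>0$ such that, for large $n$, all but $\e n$ singular values of the Toeplitz matrix exceed $\delta$. A negligible matrix has only $o(n)$ singular values above $\delta$, and the lemma follows.
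\end{proof}

\subsection{The number of nodes}

\begin{thm}\label{thm:half}
Let $\g\in\{\frac32,\frac52,\ldots\}$. There are $c,C>0$ such that, for all large $n$,
$$
 M_n+cn\le N_{2n-1}(\CW_{\a,\b,\g})\le M_n+Cn .
$$
\end{thm}

\begin{proof}
By \cite[Theorem 4.2]{X12}, $\CW_{\a,\b,-\frac12}$ has a positive rule of degree $4k-1$ with $2k(k+1)$ nodes in $\square$, for every $k$. Multiply its weights by the values of the polynomial $((1-x^2)(1-y^2))^{\g+\frac12}$ and omit the zero weights. The result is a positive rule of degree $4k-4\g-3$ for $\CW_{\a,\b,\g}$. This proves the upper bound.

For the lower bound, take a positive rule of degree $2n-1$ with nodes in $\square$, and let $Q$ be as in \eqref{Q}. The interval $I$ contains $r\asymp n$ disjoint intervals $[\t,\t+3R(L+1)/n)$. For each of them, Lemma \ref{lem:nodes} at the points $\t+3Ri/n$ provides $L$ nodes $z_n(\t;q_i)$, with $q_i$ as in Lemma \ref{lem:nonorth}. By Lemmas \ref{lem:kernel} and \ref{lem:nonorth}, two of these nodes, $z_k$ and $z_l$, satisfy
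$$
 4\eta^2\le\frac{K_{n-1}(z_k,z_l)^2}{K_{n-1}(z_k,z_k)K_{n-1}(z_l,z_l)}
 =\frac{Q_{kl}^2}{(1-Q_{kk})(1-Q_{ll})}\le\frac{Q_{kk}Q_{ll}}{(1-Q_{kk})(1-Q_{ll})}.
$$
Hence $Q_{kk}\ge\eta$ or $Q_{ll}\ge\eta$. We obtain a set $\mathcal B$ of $r$ indices with $Q_{kk}\ge\eta$. As $\l_kK_{n-1}(z_k,z_k)\le1$, Lemma \ref{lem:kernel} also gives
\begin{equation}\label{top}
 \sum_{k\in\mathcal B}\l_k\big[K_n(z_k,z_k)-K_{n-1}(z_k,z_k)\big]=o(n).
\end{equation}

Let $\Pi_{\mathcal B}$ be the coordinate projection of $\RR^N$ onto the indices in $\mathcal B$. The matrix $Q\Pi_{\mathcal B}Q$ has its eigenvalues in $[0,1]$, rank at most $r$, and trace at least $\eta r$. Its spectral projection $Q_1$ for the interval $[\eta/2,1]$ therefore satisfies
$$
 \rank Q_1\ge\frac{\eta r}2,\qquad Q_1\le Q,\qquad Q_1\le\frac2\eta\,Q\Pi_{\mathcal B}Q .
$$
Let the columns of $Y$ be the images under \eqref{embed} of an orthonormal basis of $\CV_n$. Then $QY=Y$, and \eqref{top} shows that $\tr(Y^TQ_1Y)=o(n)$. So $Y^TQ_1Y$ has norm $o(1)$, up to a matrix of rank $o(n)$. Let the columns of $X$ be the coordinates of the $V_k$ in that basis. Since $\tr(X^TX)=\tr G=O(n)$, the matrix $Z:=X^TY^TQ_1YX$ is negligible.

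The entries of $G':=X^TY^TYX$ are the cubature sums of the products $V_kV_l$. All $V_k$ have leading term $2^{n-2}x^ky^{n-k}$, so $V_{k+1}V_l-V_kV_{l+1}\in\Pi_{2n-1}^2$. Exactness of the rule gives $\Delta G'=\Delta G$. On the other hand, $G'-Z=X^TY^T(Q-Q_1)YX$. By Lemma \ref{lem:gram},
$$
 n-o(n)=\rank(\Delta G-\Delta Z)=\rank\Delta(G'-Z)\le2(\rank Q-\rank Q_1).
$$
By \eqref{Q} we conclude that $N\ge\dim\Pi_{n-1}^2+\frac n2+\frac{\eta r}2-o(n)$, which is at least $M_n+cn$ for large $n$.
\end{proof}

This completes the proof of \eqref{main}, and it answers the question left open in \cite{X12} for positive rules with nodes in the square.

\begin{cor}
The equality $N_{2n-1}(\CW_{\a,\b,\g})=M_n$ holds for infinitely many $n$ if and only if $\g=\pm\frac12$.
\end{cor}

We have not determined the second term of $N_m$ when $\g+\frac12\notin\ZZ$. The lower bound \eqref{lower} is $m^2/6-O(m)$, but the error in Theorem \ref{thm:upper} is only $o(m^2)$. The rules computed in \cite{FS,XG} suggest that $N_m(1)=m^2/6+O(m)$. The best constants in Theorem \ref{thm:half} are not known either.

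\begin{thebibliography}{99}

\bibitem{BRV}
A. Bondarenko, D. Radchenko and M. Viazovska,
Optimal asymptotic bounds for spherical designs,
\textit{Ann. of Math.} \textbf{178} (2013), 443--452.

\bibitem{Dai}
F. Dai,
Multivariate polynomial inequalities with respect to doubling weights and $A_\infty$ weights,
\textit{J. Funct. Anal.} \textbf{235} (2006), 137--170.

\bibitem{FS}
M. Festa and A. Sommariva,
Computing almost minimal formulas on the square,
\textit{J. Comput. Appl. Math.} \textbf{236} (2012), 4296--4302.

\bibitem{F}
B. Fuglede,
Commuting self-adjoint partial differential operators and a group theoretic problem,
\textit{J. Funct. Anal.} \textbf{16} (1974), 101--121.

\bibitem{G}
L. M. Graves,
Some mapping theorems,
\textit{Duke Math. J.} \textbf{17} (1950), 111--114.

\bibitem{HL}
H. Helson and D. Lowdenslager,
Prediction theory and Fourier series in several variables,
\textit{Acta Math.} \textbf{99} (1958), 165--202.

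\bibitem{H}
X. Huang,
Polynomial spaces are locally Paley--Wiener: spectral geometry and sampling redundancy,
arXiv:2611.25844.

\bibitem{K74}
T. H. Koornwinder,
Orthogonal polynomials in two variables which are eigenfunctions of two algebraically independent partial differential operators, I, II,
\textit{Indag. Math.} \textbf{36} (1974), 48--66.

\bibitem{L}
D. S. Lubinsky,
A new approach to universality limits involving orthogonal polynomials,
\textit{Ann. of Math.} \textbf{170} (2009), 915--939.

\bibitem{MT}
G. Mastroianni and V. Totik,
Weighted polynomial inequalities with doubling and $A_\infty$ weights,
\textit{Constr. Approx.} \textbf{16} (2000), 37--71.

\bibitem{Mi}
C. A. Micchelli,
Interpolation of scattered data: distance matrices and conditionally positive definite functions,
\textit{Constr. Approx.} \textbf{2} (1986), 11--22.

\bibitem{M}
H. M. M\"oller,
Kubaturformeln mit minimaler Knotenzahl,
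\textit{Numer. Math.} \textbf{25} (1976), 185--200.

\bibitem{MP}
C. R. Morrow and T. N. L. Patterson,
Construction of algebraic cubature rules using polynomial ideal theory,
\textit{SIAM J. Numer. Anal.} \textbf{15} (1978), 953--976.

\bibitem{P}
A. Papoulis,
Generalized sampling expansion,
\textit{IEEE Trans. Circuits and Systems} \textbf{24} (1977), 652--654.

\bibitem{RS}
C. Riener and M. Schweighofer,
Optimization approaches to quadrature: new characterizations of Gaussian quadrature on the line and quadrature with few nodes on plane algebraic curves, on the plane and in higher dimensions,
\textit{J. Complexity} \textbf{45} (2018), 22--54.

\bibitem{SX}
H. J. Schmid and Y. Xu,
On bivariate Gaussian cubature formulae,
\textit{Proc. Amer. Math. Soc.} \textbf{122} (1994), 833--842.

\bibitem{St}
A. H. Stroud,
\textit{Approximate calculation of multiple integrals},
Prentice-Hall, Englewood Cliffs, N.J., 1971.

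\bibitem{Sz}
G. Szeg\H{o},
\textit{Orthogonal polynomials}, 4th ed.,
Amer. Math. Soc., Providence, R.I., 1975.

\bibitem{TZ}
E. E. Tyrtyshnikov and N. L. Zamarashkin,
Spectra of multilevel Toeplitz matrices: advanced theory via simple matrix relationships,
\textit{Linear Algebra Appl.} \textbf{270} (1998), 15--27.

\bibitem{XG}
H. Xiao and Z. Gimbutas,
A numerical algorithm for the construction of efficient quadrature rules in two and higher dimensions,
\textit{Comput. Math. Appl.} \textbf{59} (2010), 663--676.

\bibitem{X12}
Y. Xu,
Minimal cubature rules and polynomial interpolation in two variables,
\textit{J. Approx. Theory} \textbf{164} (2012), 6--30; arXiv:1102.0055.

\bibitem{X17}
Y. Xu,
Minimal cubature rules and polynomial interpolation in two variables II,
\textit{J. Approx. Theory} \textbf{214} (2017), 49--68; arXiv:1603.08162.

\bibitem{X18}
Y. Xu,
Optimal points for cubature rules and polynomial interpolation on a square,
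arXiv:1709.00651.

\bibitem{X24}
Y. Xu,
Minimal cubature rules and Koornwinder polynomials,
arXiv:2407.09903.

\end{thebibliography}
\end{document}
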